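\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\K}{{\mathbb K}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\pf}{\noindent{\bf Proof}. }
\newcommand{\eop}{\hfill$\Box$\vspace{2mm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}

\title{Infinitely many closed geodesics on Finsler manifolds with finite non-cyclic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Finsler metric, reversible or not, on a closed manifold with finite non-cyclic fundamental group has infinitely many geometrically distinct closed geodesics. No nondegeneracy or curvature condition is imposed. The number of prime closed geodesics grows at least logarithmically with the length, and the sum of their reciprocal lengths diverges. Together with Katok's examples, this determines the spherical space forms and the closed three-manifolds which carry a Finsler metric with finitely many closed geodesics. In dimension three they are exactly the lens spaces. The proof combines Smith theory for the iteration map with the action of the deck group on the critical groups.
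\end{abstract}

\tableofcontents

\section{Introduction and results}

Let $M$ be a closed connected manifold of dimension $n\ge2$. A {\bf Finsler metric} on $M$ is a function $F:TM\to[0,\infty)$ which is positively homogeneous of degree one, smooth and positive off the zero section, and such that $F^2$ has positive definite fiberwise Hessian there. We do not assume that $F$ is reversible. The closed geodesics are the nonconstant critical points of the energy
$$
{\cal L}(\gamma)=\int_0^1F(\gamma,\dot\gamma)^2\,dt\qquad\hbox{on}\quad\Lambda M=W^{1,2}(S^1,M).
$$
A closed geodesic is {\bf prime} if it is not an iterate $c^m(t)=c(mt)$ with $m\ge2$. Let $\ell(c)$ be the length of $c$, and let $N(t)$ be the number of prime closed geodesics of length at most $t$, counted up to shifts of the parameter. At most two of them have the same image.

The classical criterion for infinitely many closed geodesics is due to Gromoll and Meyer \cite{GM}. It was extended to Finsler metrics by Matthias \cite{Ma}, and the underlying Morse theory is developed in \cite{Ra,BL,Lu}. Combined with the work of Vigu\'e-Poirrier and Sullivan \cite{VS}, it applies when $\pi_1(M)$ is finite and the rational cohomology algebra of the universal covering needs two generators. It therefore gives nothing for spherical space forms. For Riemannian metrics these were treated recently in \cite{OA}, and the projective spaces in \cite{CDZ}. Both proofs depend on reversing loops. They cannot extend to all Finsler metrics, since Katok \cite{Ka,Zi} constructed irreversible metrics with finitely many closed geodesics on the compact symmetric spaces of rank one. His metrics descend to all lens spaces.

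In Finsler geometry the question is thus {\it which manifolds admit a metric with finitely many closed geodesics}. On space forms with nontrivial fundamental group, the earlier results known to us give finite lower bounds, often for bumpy metrics \cite{LLX,RT2,DLW,LQ}. They give infinitely many closed geodesics only under a condition on the metric, such as genericity \cite{BTZ,RT2} or the existence of a special closed geodesic \cite{BK}, \cite[Theorem 1.11]{Lu}. We show that no condition is needed once the fundamental group is not cyclic.

\vspace{2mm}
\noindent{\bf Notation.} We write $|\gamma|={\cal L}(\gamma)^{1/2}$, for paths as well as loops. If $Z$ is a space of paths, then $Z^t=\{\gamma\in Z\,|\,|\gamma|<t\}$. Homology and cohomology have coefficients in a field $\K$. When $\Gamma=\pi_1(M)$ is finite, $X$ denotes the universal covering of $M$. All coverings carry the lifted metric.

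\subsection{The main theorem}

\begin{theorem}\label{th:main}
Let $(M,F)$ be a closed Finsler manifold whose fundamental group is finite and not cyclic. Then $(M,F)$ has infinitely many geometrically distinct closed geodesics. More precisely,
\begin{equation}\label{e:growth}
\liminf_{t\to\infty}\frac{N(t)}{\log t}>0\qquad\hbox{and}\qquad\sum_{c\ {\rm prime}}\frac1{\ell(c)}=\infty .
\end{equation}
\end{theorem}

For example, the theorem applies to every Finsler metric on the Poincar\'e homology sphere. It says nothing about the least number of closed geodesics when the fundamental group is cyclic.

\subsection{Applications}

A cyclic group acting freely and orthogonally on an odd-dimensional sphere lies in a maximal torus, and Katok's metrics are invariant under such a torus. In even dimensions they are invariant under the antipodal map. Hence Theorem~\ref{th:main} gives

\begin{corollary}\label{cor:forms}
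A spherical space form $S^n/\Gamma$ admits a Finsler metric with finitely many prime closed geodesics if and only if $\Gamma$ is cyclic.
\end{corollary}

Rademacher and Taimanov \cite{RT1} proved that every Finsler metric on a closed three-manifold with infinite fundamental group has infinitely many closed geodesics. By Perelman's theorem \cite{MT} the other closed three-manifolds are spherical space forms. Counting $S^3$ and $\R P^3$ as lens spaces, we obtain

\begin{corollary}\label{cor:three}
A closed connected three-manifold admits a Finsler metric with finitely many prime closed geodesics if and only if it is a lens space.
\end{corollary}

\subsection{Two theorems on sublevel sets}

The first theorem limits the lifetime of a homology class which does not survive in the whole loop space.

\begin{theorem}\label{th:fill}
Let $L$ be a closed Finsler manifold of dimension $n\ge3$ whose universal covering is closed and has the $\K$-homology of $S^n$. Put $\Lambda=\Lambda L$. There are $\alpha,C>0$ such that for all $t>0$ and $j\ge0$:
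\begin{description}
\item[(i)] a class in $H_j(\Lambda^t)$ which vanishes in $H_j(\Lambda)$ vanishes in $H_j(\Lambda^{t+C})$;
\item[(ii)] the map $H_j(\Lambda^t)\to H_j(\Lambda)$ is zero if $j\ge\alpha t+C$, and onto if $j\le\alpha t-C$.
\end{description}
\end{theorem}

For spheres, (ii) is the resonance theorem of Hingston and Rademacher \cite{HR}; see also \cite{COS}. Statement (i) was proved with $\F_2$ coefficients for Riemannian spheres in \cite{OA}, and for projective spaces in \cite{CDZ}. We need other fields, homology spheres and their quotients, so we give a complete proof. Its plan, a two-parameter cutting identity for based loops followed by a Mayer--Vietoris argument, is the same as in \cite{CDZ}.

The second theorem is the main step. Put
\begin{equation}\label{e:f}
f(t)=\dim\ker\bigl(H_*(\Lambda^t)\to H_*(\Lambda)\bigr)=\dim{\rm coker}\bigl(H^*(\Lambda)\to H^*(\Lambda^t)\bigr).
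\end{equation}

\begin{theorem}\label{th:unb}
Under the assumptions of Theorem~\ref{th:main}, suppose that $X$ is a rational homology sphere of odd dimension and that $N(t)<\infty$ for all $t$. Then there are a prime $p$, for which $X$ is an $\F_p$-homology sphere, and a finite covering $L$ of $M$ with the following property. If $f$ is defined by $\Lambda L$ and $\K=\F_p$, then for every $K>0$ there is an open interval $J\ne\emptyset$ such that $f\ge K$ on $\bigcup_{k\ge0}p^kJ$.
\end{theorem}

\subsection{Basic idea of the proof}

Let $\Z_p\subset S^1$ act by rotating loops. The fixed set of $\Lambda^{pt}$ is a copy of $\Lambda^t$. By the Smith inequality, a suitable count of classes in $\Lambda^t$ does not decrease when $t$ is replaced by $pt$. If the count is bounded, it is therefore maximal on arbitrarily long intervals, and there the Smith inequality is an equality. We take this scheme from \cite{OA,CDZ}, where $p=2$ and the count is equivariant under reversal. The use of the Smith inequality together with a bound on lifetimes goes back to Shelukhin \cite{Sh} and, for Reeb flows, to \c Cineli, Ginzburg and G\"urel \cite{CGG}.

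For $n\ge5$ we take $p$ large and count the cohomology of the mapping cone of a map from a truncation of $C^*(\Lambda X)$ to $C^*(\Lambda^tX)$. We show that in the case of equality the classes gained or lost at a critical level {\it split as a direct sum over the critical orbits}. The deck transformations preserving a closed geodesic form a cyclic group. So these classes form $\Gamma$-modules induced from cyclic subgroups. Raising the truncation, on the other hand, contributes one-dimensional modules. When $\Gamma$ is not cyclic, a congruence prevents the two contributions from cancelling, and the count cannot stay bounded.

For $n=3$ the contributions of successive truncations overlap in degree, and this argument fails. We work instead on $\R P^3$ with $p=2$. There, equality forces every class in a sublevel of the noncontractible component to survive. It follows that $\Gamma$ preserves a closed geodesic.

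\vspace{2mm}
\noindent{\bf Organization of the paper.} Section~\ref{sec:2} collects facts about critical groups and finite groups. Theorem~\ref{th:fill} is proved in Section~\ref{sec:3}. Section~\ref{sec:4} computes the effect of the iteration map on truncations. Theorems~\ref{th:unb} and \ref{th:main} are proved in Sections~\ref{sec:5} and \ref{sec:6}. Appendix~\ref{app} states the Smith theory that we use.

\section{Critical groups and deck transformations}\label{sec:2}

If $N(t)=\infty$ for some $t$, then (\ref{e:growth}) is trivial. So we assume that $N(t)<\infty$ for all $t$, except in Section~\ref{sec:3}, where this is not needed.

Let $L\to M$ be a covering of finite degree $d$. Each prime closed geodesic of $L$ covers a prime closed geodesic of $M$ of no greater length, and at most $d$ of them cover the same one. Thus our assumption passes to $L$, and {\it it suffices to prove (\ref{e:growth}) for $L$}.

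Put $\Lambda=\Lambda L$. We call $s>0$ {\bf critical} if it is the length of a closed geodesic. The critical values are discrete, and each of them carries finitely many critical orbits $O=S^1\cdot c$. We write $s\pm$ for $s\pm\eta$ with $\eta>0$ sufficiently small. The critical groups of an orbit of length $s$ are $C_*(O)=H_*(\Lambda^s\cup O,\Lambda^s)$.

\begin{proposition}\label{prop:morse}
\begin{description}
\item[(i)] For each $s>0$ and each prime $p$, the space $\Lambda^s$ is $\Z_p$-equivariantly homotopy equivalent to a finite-dimensional manifold, and $\dim H_*(\Lambda^s)<\infty$. If $[a,b)\subset(0,\infty)$ contains no critical value, then $H_*(\Lambda^b,\Lambda^a)=0$.
\item[(ii)] The inclusions induce an isomorphism $\bigoplus_OC_*(O)\cong H_*(\Lambda^{s+},\Lambda^s)$, where $O$ runs over the critical orbits of length $s$.
\item[(iii)] For a prime closed geodesic $c$, the dimension of $C_*(S^1\cdot c^m)$ is bounded in $m$. Moreover, $C_i(S^1\cdot c^m)=0$ unless $|i-m\hat\mu(c)|\le3n$, where $\hat\mu(c)\ge0$ is the mean index.
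\end{description}
\end{proposition}

These facts are standard for every field $\K$; see \cite{GM,Ra,BL}. The bound in (iii) follows from \cite[Theorem 1.10, Lemma 8.1(b) and the proof of Claim 5.4]{Lu}. The range of degrees follows from the shifting theorem and Bott's iteration inequalities.

\begin{lemma}\label{lem:stab}
The stabilizer in $\Gamma$ of a critical orbit $S^1\cdot c\subset\Lambda X$ is cyclic.
\end{lemma}

\pf We may assume that $c$ is prime. An element $g$ of the stabilizer satisfies $gc(t)=c(t+\theta_g)$ for a unique $\theta_g\in S^1$. The map $g\mapsto\theta_g$ is a homomorphism. It is injective because $\Gamma$ acts freely on $X$. \eop

The next lemma is a form of the fact that a non-cyclic group has nontrivial Artin exponent \cite{La}.

\begin{lemma}\label{lem:nu}
Let $\Gamma$ be a finite non-cyclic group. There are a subgroup $G\subset\Gamma$, a prime $r$ and infinitely many primes $p$ for which there is an integer valued function $\nu$ on finite-dimensional $\F_p[G]$-modules such that:
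\begin{description}
\item[(i)] $\nu$ is additive on short exact sequences;
\item[(ii)] $\nu(V)=1$ if $\dim V=1$;
\item[(iii)] $r$ divides $\nu(V)$ if $V$ is induced from a cyclic subgroup.
\end{description}
\end{lemma}

\pf If some Sylow $r$-subgroup $G$ is not cyclic, take $\nu=\dim$ and any $p$.

Otherwise $\Gamma$ is a semidirect product of two cyclic groups of coprime orders \cite[\S5.4]{Wo}. The action is nontrivial since $\Gamma$ is not cyclic. So for some primes $q\ne r$, an $r$-subgroup $P$ acts nontrivially on a normal cyclic $q$-subgroup. As $q\ne r$, it acts nontrivially on the subgroup $Q$ of order $q$. In particular $q\ge3$. Put $G=Q\rtimes P$, and let $p$ be a primitive root modulo $q$. By Dirichlet's theorem there are infinitely many such primes.

The $q$-th cyclotomic polynomial is irreducible over $\F_p$. Hence $\F_p[Q]=\F_p\oplus D$ with $D$ simple of dimension $q-1\ge2$. If $V|_Q\cong\F_p^a\oplus D^b$, put $\nu(V)=a-b$. Then (i) and (ii) hold. Let $V$ be induced from a module $V_0$ over a cyclic subgroup $H$. If $H\cap Q$ is trivial, then $V|_Q$ is free and $\nu(V)=0$. If $H\supset Q$, then $V|_Q$ is a sum of $[G:H]$ conjugates of $V_0|_Q$, all isomorphic to $V_0|_Q$. The index is a power of $r$, and it exceeds one because $G$ is not cyclic. \eop

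\section{Proof of Theorem~\ref{th:fill}}\label{sec:3}

Let $X$ be the universal covering of $L$, and let $\Omega_{xy}$ be the space of $W^{1,2}$-paths in $X$ from $x$ to $y$. In this section ``const'' denotes a number which is independent of degrees and levels.

We parametrize subpaths linearly on $[0,1]$. We concatenate two paths $a,b$ by giving them times proportional to $|a|+1$ and $|b|+1$. Both operations are continuous, and
\begin{equation}\label{e:size}
\bigl|a|_{[0,s]}\bigr|+\bigl|a|_{[s,1]}\bigr|\le|a|,\qquad|ab|\le|a|+|b|+1 .
\end{equation}
The energy of a concatenation is convex in the times given to the pieces. Hence changes of these times, like the contraction of pieces of bounded size to a point, can be made by homotopies which raise levels by at most const.

Call a homotopy equivalence of path spaces {\bf bounded} if it, its inverse and the two homotopies raise levels by at most const. Concatenation with fixed paths gives bounded equivalences between the spaces $\Omega_{xy}$. By the Serre spectral sequence, the Pontryagin algebra $H_*(\Omega_{yy})$ is $\K[U]$ with $\deg U=n-1$. We also write $U^k$ for the corresponding classes of the other path spaces. Put
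$$
\kappa_k=\inf\{t\,|\,U^k\hbox{ comes from }H_*(\Omega_{yy}^t)\}.
$$
Then $\kappa_{k+l}\le\kappa_k+\kappa_l+1$. Also $\kappa_k\to\infty$, since every sublevel has the homotopy type of a finite-dimensional manifold.

\vspace{2mm}
\noindent{\bf Step 1}. {\it Cutting a loop} (cf. \cite{GH}).

Fix $x\ne y$ and an auxiliary Riemannian metric. Let $D'$ be an open tubular neighborhood of the diagonal $D\subset X\times X$. We take it so small that its pairs are joined by unique short arcs and that it contains neither $(x,y)$ nor $(y,x)$. For a map $e:Z\to X\times X$, excision and the cap product with the Thom class of $D$ give a natural map
\begin{equation}\label{e:cap}
H_*(Z,Z\setminus e^{-1}D)\longrightarrow H_{*-n}(e^{-1}D').
\end{equation}

Let $z\in H_j(\Omega^t_{xx})$. Apply (\ref{e:cap}) to $z\times[0,1]$ and $e(a,s)=(a(s),y)$. Then cut $a$ at $s$ and join both new ends to $y$ by short arcs. By (\ref{e:size}) we get
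$$
\delta z\in H_{j+1-n}\bigl((\Omega_{xy}\times\Omega_{yx})^{t+c}\bigr).
$$
Here a product is filtered by the sum of the levels of the factors, and $c$ is a constant. Exchanging $x$ and $y$, we define $\delta\theta\in H_*((\Omega_{yx}\times\Omega_{xy})^{T+c})$ for $\theta\in H_*(\Omega^T_{yy})$.

\begin{claim}\label{cl:unit}
If $\theta=U^k$ with $k\ge1$, then the component of $\delta\theta$ in $H_0(\Omega_{yx})\otimes H_{(k-1)(n-1)}(\Omega_{xy})$ is nonzero.
\end{claim}

\pf Let $\pi:P\to X$ send a path ending at $y$ to its initial point. The map $(b,s)\mapsto b|_{[s,1]}$ takes $\theta\times[0,1]$ to a class in $H_*(P,\Omega_{yy})$ with boundary $\pm\theta\ne0$. The component in question is, up to sign, the image of this class under
$$
H_*(P,\Omega_{yy})\to H_*\bigl(P,\pi^{-1}(X\setminus\{x\})\bigr)\cong H_{*-n}(\Omega_{xy}).
$$
The first map is an isomorphism, since $X\setminus\{x\}$ is simply connected and $\K$-acyclic. \eop

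\noindent{\bf Step 2}. {\it An identity with four terms.}

On $\Omega^t_{xx}\times\Omega^T_{yy}\times[0,1]^2$ put $e(a,b,s,s')=(a(s),b(s'))$. On $e^{-1}D'$ exchange the tails of $a$ and $b$, inserting short arcs:
$$
(a,b,s,s')\longmapsto\bigl(a|_{[0,s]}\,b|_{[s',1]},\ b|_{[0,s']}\,a|_{[s,1]}\bigr)\in\Omega_{xy}\times\Omega_{yx}.
$$
The class $z\times\theta\times\partial[0,1]^2$ is zero, hence so is its image under (\ref{e:cap}) and this map. The set $e^{-1}D'$ misses the four corners of the square. So the image is a sum of four classes, one for each side. Write symbolically $\delta z=z'\otimes z''$ and $\delta\theta=\theta'\otimes\theta''$. After increasing $c$, the sides $s=0$, $s=1$, $s'=0$ and $s'=1$ give, in this order,
\begin{equation}\label{e:four}
\pm\,\theta''\otimes\theta'z\ \pm\ z\theta''\otimes\theta'\ \pm\ z'\theta\otimes z''\ \pm\ z'\otimes\theta z''=0
\end{equation}
in $H_*((\Omega_{xy}\times\Omega_{yx})^{t+T+c})$. For instance, the first term is the image of $\delta\theta\times z$ under $(b',b'',a)\mapsto(b'',b'a)$.

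\vspace{2mm}
\noindent{\bf Step 3}. {\it There is $\mu>0$ such that $|\kappa_k-k\mu|\le{\rm const}$.}

Let $\omega_k$ be the cohomology class dual to $U^k$, on $\Omega_{xy}$ or on $\Omega_{yx}$. Increasing $c$ again, we may assume that $\omega_k$ vanishes below the level $\kappa_k-c$.

Take $\theta=U^k$ and $z=U^l$ with $0\le l<k$. Forget the filtration in (\ref{e:four}) and evaluate $\omega_{k-1}$ on the first factor. The last two terms vanish for reasons of degree. The first gives a nonzero multiple of $U^l$ by Claim~\ref{cl:unit}. So the second is nonzero, that is, $\omega_l\times\omega_{k-1-l}$ does not vanish on $\delta U^k$.

This product class vanishes below the level $\kappa_l+\kappa_{k-1-l}-2c$. Therefore
$$
\kappa_k\ge\kappa_l+\kappa_{k-1-l}-3c\ge\kappa_l+\kappa_{k-l}-{\rm const}.
$$
Thus $(\kappa_k)$ is additive up to a bounded error, and so it stays at bounded distance from a linear sequence $k\mu$. We have $\mu>0$ since $\kappa_k\to\infty$. Put $\alpha=(n-1)/\mu$.

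\vspace{2mm}
\noindent{\bf Step 4}. {\it If $z\in H_*(\Omega^t_{xx})$ vanishes in $\Omega_{xx}$, then it vanishes in $\Omega_{xx}^{t+{\rm const}}$.}

Take the least $k\ge1$ with $h:=\kappa_{k-1}-c\ge t+c$. Let $\theta$ represent $U^k$ at the level $T=\kappa_k+1$. Then $T\le t+{\rm const}$ and $T-h\le{\rm const}$. So we can choose $T'=t+{\rm const}$ larger than $t+c$, $T+c$ and $t+T+c-h+1$. The sublevel in (\ref{e:four}) lies in the union of the open sets $\Omega^h_{xy}\times\Omega_{yx}$ and $\Omega_{xy}\times\Omega^{T'}_{yx}$. By excision, (\ref{e:four}) gives an identity in
$$
H_*(\Omega_{xy},\Omega_{xy}^h)\otimes H_*(\Omega_{yx}^{T'}).
$$
Evaluate a lift $\omega\in H^*(\Omega_{xy},\Omega^h_{xy})$ of $\omega_{k-1}$ on the first factor.

The fourth term vanishes, because its first paths lie below $t+c\le h$. The second and third terms come from $H_*(\Omega_{xy}\times\Omega^{T'}_{yx})$. There the second is zero, since $z$ vanishes in $\Omega_{xx}$. The third is killed by $\omega$ for reasons of degree. What remains is
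$$
\theta_0z=0\quad\hbox{in }H_*(\Omega^{T'}_{yx}),
$$
where $\theta_0\in H_0(\Omega_{yx}^{T+c-h})$ is obtained by evaluating $\omega$ on $\delta\theta$ in the same way. By Claim~\ref{cl:unit}, $\theta_0$ has nonzero augmentation.

A fixed sublevel of the connected space $\Omega_{yx}$ lies in one component of a larger sublevel, as it can be deformed into a compact set of broken geodesics. So at a bounded level $\theta_0$ is a nonzero multiple of one fixed path $\sigma$. Thus $\sigma z$ vanishes at the level $t+{\rm const}$. Since concatenation with $\sigma$ is a bounded equivalence, the same holds for $z$.

\vspace{2mm}
\noindent{\bf Step 5}. {\it Passage to free loops.}

Consider the following property of a path space $Z$: there is $C>0$ such that for all $t>0$,
\begin{description}
\item[(a)] $H_j(Z^t)\to H_j(Z^{t+C})$ is zero if $j\ge\alpha t+C$;
\item[(b)] $H_j(Z,Z^t)\to H_j(Z,Z^{t+C})$ is zero if $j\le\alpha t-C$.
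\end{description}
The property is invariant under bounded equivalences. For $Z=\Omega_{xx}$, (a) follows from Steps 3 and 4. As for (b), Step 4 shows that after a bounded increase of $t$ a relative class comes from $H_j(Z)$. By Step 3 this group is carried by $Z^t$.

For an open set $V\subset L$ put $\Lambda_V=\{\gamma\in\Lambda\,|\,\gamma(0)\in V\}$. If $V$ is nonempty and convex for an auxiliary Riemannian metric, then $\Lambda_V$ is boundedly equivalent to the based loop space of $L$. That space is a finite disjoint union of spaces $\Omega_{xy}$, so it has the property.

Suppose that $\Lambda_V$, $\Lambda_{V'}$ and $\Lambda_{V\cap V'}$ have the property with the constant $C$. Let $z\in H_j(\Lambda^t_{V\cup V'})$ with $j\ge\alpha(t+C)+C+1$. The Mayer--Vietoris boundary of $z$ vanishes at the level $t+C$. There $z$ is a sum of classes from $\Lambda_V$ and $\Lambda_{V'}$, and these vanish at the level $t+2C$. This proves (a) for $\Lambda_{V\cup V'}$. The relative Mayer--Vietoris sequence gives (b) in the same way. By induction on the number of sets in a finite convex cover, $\Lambda$ has the property.

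Now (ii) is immediate, with a larger constant. Statement (i) follows from (a) if $j\ge\alpha t+C$, and from (b) if $j+1\le\alpha t-C$. The remaining degrees fall into the second range after $t$ is increased by $(2C+1)/\alpha$. \eop

\section{The iteration map and truncations}\label{sec:4}

In this section $p$ is an odd prime, $\K=\F_p$, and $X$ is a closed simply connected $\K$-homology sphere of odd dimension $n\ge5$. Put $\Lambda=\Lambda X$ and ${\cal H}=H^*(\Lambda)$. We use the notation $\hat H$ and $R$ of Appendix~\ref{app}.

Let $\tau_{\le j}$ be the truncation of a cochain complex which keeps the cocycles of degree $j$ and everything of lower degree. Put $Y_j=\tau_{\le j}C^*(\Lambda)$, so that $H^*(Y_j)={\cal H}^{\le j}$. The iteration map $\gamma\mapsto\gamma^p$ identifies $\Lambda$ with the fixed set of $\Z_p$. Restriction to this set gives
$$
\Phi_j:\hat H(Y_j)\longrightarrow{\cal H}\otimes R .
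$$
For $s>0$ define
$$
j(s)=(n-1)\lfloor s\rfloor+1\quad\hbox{if }s\notin\Z,\qquad j(s)=(n-1)s\quad\hbox{if }s\in\Z .
$$
Put $e(s)=1$ if $s$ is an integer prime to $p$, and $e(s)=0$ otherwise.

\begin{proposition}\label{prop:iter}
\begin{description}
\item[(i)] ${\cal H}$ has a basis $1,\xi_w,\xi'_w$ $(w\ge1)$, where $\deg\xi_w=(n-1)w$ and $\deg\xi'_w=(n-1)w+1$.
\item[(ii)] The image of $\Phi_{j(s)}$ is ${\cal H}^{\le j(s/p)}\otimes R$. Its kernel has dimension $e(s)$ in each degree.
\item[(iii)] If $p\nmid w$ and $\xi'_w$ vanishes on $\Lambda^t$, then so does $\xi_w$.
\end{description}
\end{proposition}

\pf {\bf Step 1}. {\it A model for the truncations.}

Let $S$ be the simplicial circle with $p$ cyclically oriented edges. Then $\bar S=S/\Z_p$ is the standard simplicial circle. For $\Sigma=S$ or $\bar S$, let $A(\Sigma)$ be the normalized total complex of the simplicial cochain complex $k\mapsto C^*(X^{\Sigma_k})$. Here $C^i(X^{\Sigma_k})$ has total degree $i-k$. Since $X$ is simply connected, evaluation gives a quasi-isomorphism $A(\Sigma)\to C^*({\rm Map}(|\Sigma|,X))$ which is natural in $\Sigma$ \cite{An,Jo,PT}. Thus $A(S)$ models $C^*(\Lambda)$ with its $\Z_p$-action, and $A(S)\to A(\bar S)$ models the restriction to the fixed set.

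Let $A_w(\Sigma)$ be the subcomplex obtained by applying $\tau_{\le wn}$ in each simplicial degree. The quotient $A_w/A_{w-1}$ computes the part of weight $w$ in the Hochschild homology of the exterior algebra $H^*(X)$ on a generator $x$. For $\bar S$ and $w\ge1$, this part of the normalized Hochschild complex has the basis
\begin{equation}\label{e:words}
1\otimes x^{\otimes w}\quad(k=w),\qquad x\otimes x^{\otimes(w-1)}\quad(k=w-1).
\end{equation}
Its differential is zero because $n$ is odd. The total degrees are $(n-1)w$ and $(n-1)w+1$, so there are no connecting maps between different weights. This proves (i) and identifies $A_w(S)$ with $Y_{(n-1)w+1}$. The same computation holds over $\Q$. Hence $H^*(\Lambda;\Z)$ has no $p$-torsion.

\vspace{2mm}
\noindent{\bf Step 2}. {\it Proof of (ii) for $s\notin\Z$.}

Put $w=\lfloor s\rfloor$ and $v=\lfloor w/p\rfloor=\lfloor s/p\rfloor$. We have $X^{S_k}=(X^{\bar S_k})^p$, with the cyclic action. The Steenrod operations of positive degree vanish on $X^{\bar S_k}$. By (S3) the restriction to the diagonal
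$$
\hat H\bigl(\tau_{\le wn}C^*(X^{S_k})\bigr)\longrightarrow H^*(X^{\bar S_k})\otimes R
$$
is injective, with image $H^{\le vn}(X^{\bar S_k})\otimes R$.

Filter $A_w(S)$ and $A_w(\bar S)$ by $k$. The terms with $k>w$ are acyclic, so we obtain finite spectral sequences for $\hat H$. The first page for $A_w(\bar S)$ is the free $R$-module on $1$ and the words (\ref{e:words}) of weight at most $w$. This spectral sequence degenerates by Step 1. The first page for $A_w(S)$ maps isomorphically onto the span of the words of weight at most $v$. So it degenerates too, and $\Phi_{j(s)}$ is injective.

The image therefore contains the whole filtration step $k\le v-1$. Modulo that step it is generated by $1\otimes x^{\otimes v}$. It is thus ${\cal H}^{\le(n-1)v+1}\otimes R$, as claimed.

\vspace{2mm}
\noindent{\bf Step 3}. {\it Proof of (ii) for $s=w\in\Z$, and of (iii).}

The inclusions $Y_{j(w-)}\subset Y_{j(w)}\subset Y_{j(w+)}$ add the classes $\xi_w$ and $\xi'_w$ in turn. The first is injective on $\hat H$ by Step 2. Its cokernel is then a free $R$-module on one generator of even degree.

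Let $p\nmid w$. By Step 2 the maps $\Phi_{j(w\pm)}$ are injective and have the same image. This gives (ii). It also shows that $\hat H(Y_{j(w+)}/Y_{j(w-)})=0$. So in the Borel spectral sequence of $\Lambda$, the class $d_2\xi'_w$ is a nonzero multiple of $u\xi_w$. The group $\Z_p$ acts trivially on $H^*(\Lambda^t)$, since it lies in $S^1$. Naturality of $d_2$ now gives (iii).

Let $w=pv$. By Step 2 the rank of $\hat H$ grows by two from $Y_{j(w-)}$ to $Y_{j(w+)}$. So both inclusions are injective on $\hat H$, and $\Phi_{j(w)}$ is injective. Modulo ${\cal H}^{\le j(v-)}\otimes R$, its image is freely generated by an element
$$
a\,\xi_v+b\,\xi'_v\,\varepsilon u^{-1},\qquad a,b\in\K .
$$
Freeness implies $a\ne0$. Since $H^*(\Lambda;\Z)$ has no $p$-torsion, $Y_{j(w)}$ is quasi-isomorphic to the reduction of the integral truncation. The image is therefore stable under the Bockstein operator, which vanishes on ${\cal H}$ and sends $\varepsilon$ to $u$. So $b\,\xi'_v$ is an $R$-multiple of the generator. This forces $b=0$ and proves (ii). \eop

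\section{Proof of Theorem~\ref{th:unb}}\label{sec:5}

\subsection{The case $n\ge5$}

Take $G$, $r$, $p$ and $\nu$ as in Lemma~\ref{lem:nu}, with $p$ odd and so large that $X$ is an $\F_p$-homology sphere. Let $L=X$. Rescale $F$ so that $\alpha=n-1$ in Theorem~\ref{th:fill}. Define
$$
E(t,j)={\rm Cone}\bigl(Y_j\to C^*(\Lambda^t)\bigr),\qquad\beta(t,j)=\dim H^*(E(t,j)).
$$
The group $\Z_p\times\Gamma$ acts on this complex. The number $\beta(t,j)$ is the sum of the dimensions of the kernel and the cokernel of ${\cal H}^{\le j}\to H^*(\Lambda^t)$. For $s\notin\Z$ put $\beta(s)=\beta(s,j(s))$. Theorem~\ref{th:fill}(ii) and $\dim{\cal H}^i\le1$ show that
\begin{equation}\label{e:bf}
\beta-f\quad\hbox{is bounded.}
\end{equation}

By (S2) we have $\hat H(\Lambda^t)=H^*(\Lambda^{t/p})\otimes R$. Hence Proposition~\ref{prop:iter}(ii), the exact sequence of the cone and (S1) give
\begin{equation}\label{e:smith}
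\beta(t,j(s))\ \ge\ \dim\hat H^0(E(t,j(s)))\ =\ \beta(t/p,j(s/p))+e(s).
\end{equation}
In particular $\beta(s)\ge\beta(s/p)$ for $s\notin\Z$. The functions $\beta$ and $f$ are constant on a small interval to the left of each point of their domains, that point included. By (\ref{e:bf}) it therefore suffices to prove that $\beta$ is unbounded.

Suppose that $\beta$ has a finite maximum $B$. It is attained on an open interval $J$ which contains no integer and no critical value. Then $\beta(s)=B$ for all nonintegers $s\in p^kJ$, $k\ge0$. Put
$$
E_-(s)=E(s,j(s)),\qquad E_+(s)=E(s+,j(s)).
$$

\begin{claim}\label{cl:max}
For $s\in p^kJ$ with $k\ge1$, both complexes $E_\pm(s)$ are maximal in the sense of (S1).
\end{claim}

\pf If $s\notin\Z$, both ends of (\ref{e:smith}) are equal to $B$ for $t=s$ and for $t=s+$.

Let $s\in\Z$. The space ${\cal H}^{\le j(s)}$ differs by one class from each of ${\cal H}^{\le j(s\pm)}$. So $\dim H^*(E_\pm(s))\le\beta(s\pm)+1=B+1$. We show by induction on $k$ that the right end of (\ref{e:smith}) is $B+1$; then so is the left end. If $p\nmid s$, the right end is $B+e(s)=B+1$. If $p\,|\,s$, then $s/p$ is an integer in $p^{k-1}J$. So $k\ge2$, and the induction hypothesis applies. \eop

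There is an exact sequence of complexes
\begin{equation}\label{e:ses}
0\to C^*(\Lambda^{s+},\Lambda^s)\to E_+(s)\to E_-(s)\to0 .
\end{equation}
Let $W(s)$ be the kernel of $H^*(\Lambda^{s+},\Lambda^s)\to H^*(E_+(s))$. It consists of the classes whose image in $H^*(\Lambda^{s+})$ comes from ${\cal H}^{\le j(s)}$.

By Proposition~\ref{prop:morse}(ii), $H^*(\Lambda^{s+},\Lambda^s)$ is a direct sum over the critical orbits of length $s$. The same holds for $H^*_{\Z_p}(\Lambda^{s+},\Lambda^s)$, since the inclusions are equivariant. Call a subspace of either group {\bf split} if it is the sum of its intersections with the summands.

\begin{claim}\label{cl:split}
$W(s)$ is split for all $s\in p^kJ$, $k\ge0$.
\end{claim}

\pf For $k=0$ we have $W(s)=0$. Let $k\ge1$, and let $\widetilde W$ be the kernel of
$$
H^*_{\Z_p}(\Lambda^{s+},\Lambda^s)\to H^*_{\Z_p}(E_+(s)).
$$
Since $E_+(s)$ is maximal, the target injects into $\hat H(E_+(s))$. So a class lies in $\widetilde W$ exactly when its image in $\hat H(\Lambda^{s+})$ comes from $\hat H(Y_{j(s)})$. By Proposition~\ref{prop:iter}(ii) and (S2), this means that $\widetilde W$ is the preimage of $W(s/p)\otimes R$ under the restriction to the fixed set,
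$$
H^*_{\Z_p}(\Lambda^{s+},\Lambda^s)\longrightarrow H^*(\Lambda^{(s/p)+},\Lambda^{s/p})\otimes R .
$$

The component of this map at an orbit $S^1\cdot c$ factors through the summand of $S^1\cdot c^p$. Indeed, the fixed set of $\Lambda^s\cup S^1\cdot c^p$ is a copy of $\Lambda^{s/p}\cup S^1\cdot c$. By induction $W(s/p)$ is split. Hence so is $\widetilde W$.

Finally, $W(s)$ and $\widetilde W$ are the images of the connecting maps of (\ref{e:ses}). Since $E_-(s)$ is maximal, $H^*_{\Z_p}(E_-(s))\to H^*(E_-(s))$ is onto. So the forgetful map takes $\widetilde W$ onto $W(s)$. It preserves the summands, and the claim follows. \eop

The group $G$ preserves $W(s)$ and permutes the summands. By Claim~\ref{cl:split} and Lemma~\ref{lem:stab}, both $W(s)$ and $H^*(\Lambda^{s+},\Lambda^s)/W(s)$ are, in each degree, sums of modules induced from cyclic subgroups. Put
$$
\nu_i(t,j)=\nu\bigl(H^i(E(t,j))\bigr)\ \hbox{ mod }r.
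$$
From (\ref{e:ses}) we have the exact sequence
$$
0\to H^i(\Lambda^{s+},\Lambda^s)/W^i(s)\to H^i(E_+(s))\to H^i(E_-(s))\to W^{i+1}(s)\to0 .
$$
Lemma~\ref{lem:nu} now gives
\begin{equation}\label{e:const}
\nu_i(s+,j(s))=\nu_i(s,j(s))\qquad\hbox{for all $i$ and all }s\in p^kJ .
\end{equation}

Let $a<b$ be nonintegers in $p^kJ$. We pass from $E(a,j(a))$ to $E(b,j(b))$ by raising the level. At each integer $w$ we first add $\xi_w$ to the truncation, then move the level from $w$ to $w+$, and then add $\xi'_w$. By (\ref{e:const}), only the additions can change the residues $\nu_i$.

Consider the addition of a class of degree $m$. If the class vanishes on the current sublevel, then $H^{m-1}(E)$ gains one dimension. If it does not, then $H^m(E)$ loses one dimension. By Lemma~\ref{lem:nu}(ii), accordingly $\nu_{m-1}$ grows by one or $\nu_m$ drops by one. No other residue changes.

Let $w\in(a,b)$ be an integer prime to $p$, and put $m=(n-1)w$. If $\xi_w$ vanishes on $\Lambda^w$, then $\nu_{m-1}$ changes. Otherwise $\xi'_w$ does not vanish on $\Lambda^{w+}$, by Proposition~\ref{prop:iter}(iii), and $\nu_{m+1}$ changes. Since $n-1\ge4$, no other addition affects the residue which has changed. So one of $E(a,j(a))$ and $E(b,j(b))$ has nonzero cohomology in degree $m-1$ or $m+1$.

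These degrees are different for different $w$. Hence $(a,b)$ contains at most $\beta(a)+\beta(b)=2B$ integers prime to $p$. This is false for suitable $a,b$ when $k$ is large. Thus $\beta$ is unbounded. \eop

\subsection{The case $n=3$}

By \cite{MT} we may assume that $M=S^3/\Gamma$ with $\Gamma\subset SO(4)$. The groups of odd order which act freely and orthogonally on $S^3$ are cyclic \cite[\S7.5]{Wo}. So $\Gamma$ contains an involution, and this must be $-I$. Let $L=S^3/\{\pm I\}=\R P^3$ and $p=2$.

Write $\Lambda=\Lambda L=\Lambda_0\sqcup\Lambda_1$, where $\Lambda_0$ consists of the contractible loops. Accordingly $f=f_0+f_1$. Since $L\cong SO(3)$, each component is homotopy equivalent to $L\times\Omega S^3$. Its Poincar\'e series is
\begin{equation}\label{e:poinc}
(1+z+z^2+z^3)/(1-z^2).
\end{equation}
The square of every loop is contractible. So the fixed set of $\Z_2$ in $\Lambda_0^{2t}$ is a copy of the whole of $\Lambda^t$.

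\begin{claim}\label{cl:onto}
The map $H^*_{\Z_2}(\Lambda_0)\to H^*(\Lambda_0)$ is onto.
\end{claim}

\pf The statement is topological, so we may use the round metric. Its energy is a Morse--Bott function. Besides the constant loops, it has one critical manifold $L\times S^2$ for each length $k\pi$, $k\ge1$, and the index of this manifold is $2(k-1)$. On each component the Morse series equals (\ref{e:poinc}). Hence the function is perfect over $\F_2$.

Let $Z_k$ be the sublevel of $\Lambda_0$ just above the length $2k\pi$. Its total Betti number is $4+8k$. Its fixed set is the sublevel of $\Lambda$ just above $k\pi$, which also has total Betti number $4+8k$. By (S1) and (S2), the map $H^*_{\Z_2}(Z_k)\to H^*(Z_k)$ is onto. The connectivity of $(\Lambda_0,Z_k)$ tends to infinity, and the claim follows. \eop

\begin{claim}\label{cl:gain}
$f_0(2t)\ge f_0(t)+f_1(t)$ for all $t>0$.
\end{claim}

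\pf Let $V$ be the cokernel of $H^*_{\Z_2}(\Lambda_0)\to H^*_{\Z_2}(\Lambda_0^{2t})$. It is a finitely generated $\F_2[u]$-module. By the Gysin sequence, the kernel of $H^*_{\Z_2}(\Lambda^{2t}_0)\to H^*(\Lambda_0^{2t})$ consists of the multiples of $u$. Together with Claim~\ref{cl:onto}, this shows that $V/uV$ injects into the cokernel of $H^*(\Lambda_0)\to H^*(\Lambda_0^{2t})$. So ${\rm rank}\,V\le f_0(2t)$.

By (S2), $\hat H(\Lambda_0^{2t})=H^*(\Lambda^t)\otimes R$. The image of $H^*_{\Z_2}(\Lambda_0)$ in this group lies in the image of $H^*(\Lambda)\otimes R$. So ${\rm rank}\,V\ge f(t)$. \eop

By Claim~\ref{cl:gain} it suffices to show that $f_0$ is unbounded. Suppose not, and let $J$ be an open interval on which $f_0$ is maximal. Then $f_0$ is maximal on every $2^kJ$. By the same claim, $f_1=0$ on every $2^kJ$.

The space $\Lambda_1$ has nonzero homology in every degree. By Theorem~\ref{th:fill}(ii), for large $k$ there is therefore $s\in2^kJ$ with $H_*(\Lambda_1^{s+},\Lambda_1^s)\ne0$. Since $f_1(s)=f_1(s+)=0$, this group is a subquotient of $H_*(\Lambda_1)$.

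The group $\Gamma$ acts on $L$ by isometries of $F$. These are homotopic to the identity, because $SO(4)$ is connected. So $\Gamma$ acts trivially on $H_*(\Lambda_1)$, and hence on $H_*(\Lambda_1^{s+},\Lambda_1^s)$. But $\Gamma$ permutes the summands in Proposition~\ref{prop:morse}(ii). Consequently it preserves some critical orbit $S^1\cdot c\subset\Lambda_1$.

A lift $\tilde c:\R\to S^3$ of $c$ satisfies $\tilde c(t+1)=-\tilde c(t)$. For $g\in\Gamma$ we have $g\tilde c(t)=\pm\tilde c(t+\theta)$ for some $\theta$. With either sign, this is a shift of $\tilde c$. Thus $\Gamma$ stabilizes the orbit of the closed geodesic $t\mapsto\tilde c(2t)$. By Lemma~\ref{lem:stab} it is cyclic, a contradiction. \eop

\section{Proof of Theorem~\ref{th:main}}\label{sec:6}

\begin{lemma}\label{lem:count}
Let $(a_i)$ be a family of positive numbers such that $N_0(t)=\#\{i\,|\,a_i\le t\}$ is finite for all $t$. Let $C>0$ and let $p\ge2$ be an integer. Suppose that for every $A>0$ there is an open interval $J\ne\emptyset$ in $(0,\infty)$ such that each point of $\bigcup_{k\ge0}p^kJ$ lies within $C$ of a positive multiple of some $a_i>A$. Then
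$$
\sum_i\frac1{a_i}=\infty\qquad\hbox{and}\qquad\liminf_{t\to\infty}\frac{N_0(t)}{\log t}>0 .
$$
\end{lemma}

\pf We may take the intervals $J$ bounded. Suppose that the series converges. Then $N_0(t)=o(t)$. Choose $A$ with $\sum_{a_i>A}1/a_i<1/(4C)$, and write $p^kJ=(b,b')$. Counting the multiples in $[b-C,b'+C]$, we get
$$
b'-b\le2C\Bigl(\frac{b'-b+2C}{4C}+N_0(b'+C)\Bigr).
$$
Since $b'/b>1$ is fixed, this fails for large $k$.

For the second assertion take $A=6C$, with the corresponding $J$. Call a measurable set $P\subset\R$ {\it thin} if $x-y+3C\notin\bigcup_kp^kJ$ for all $x,y\in P$. We show that $[0,t]$ is a union of few thin sets, and that thin sets are small.

For $a_i>A$, divide $\R/a_i\Z$ into equal half-open arcs whose length lies between $C/2$ and $C$. Join two arcs if they contain points $x,y$ with $y-x\in[2C,4C]$ modulo $a_i$. No arc is joined to itself, and each is joined to at most $16$ others. So we can color the arcs with $17$ colors, giving joined arcs different colors. Do this for every $a_i\in(A,t+4C]$. If $x,y\in[0,t]$ have the same color for all these $a_i$, then $x-y+3C$ is not within $C$ of a positive multiple of any $a_i>A$. Hence $[0,t]$ is a union of at most $17^{N_0(t+4C)}$ thin sets.

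Let $m(t)$ be the supremum of the measures of the thin subsets of an interval of length $t$. Choose $d\ge0$ with $p^{-d}J\subset(0,1)$. Then choose a power $q$ of $p$ and an integer $l$ with $[(l-1)/q,(l+2)/q]\subset p^{-d}J$. Divide an interval of length $q^{k+1}$ into $q$ equal parts. If $y$ is in the first part and $x$ in the $(l+1)$-th, then for large $k$
$$
x-y+3C\in[(l-1)q^k,(l+2)q^k]\subset q^{k+1}p^{-d}J .
$$
So a thin set misses one of these two parts, and $m(q^{k+1})\le(q-1)m(q^k)$. It follows that $m(t)=O(t^{1-\eta})$ for some $\eta>0$. Since $t\le17^{N_0(t+4C)}m(t)$, the assertion follows. \eop

\noindent{\bf Proof of Theorem~\ref{th:main}}. As noted in Section~\ref{sec:2}, we may assume that $N(t)<\infty$ for all $t$, and we may pass to a finite covering.

\vspace{2mm}
\noindent{\bf Case 1}. {\it The algebra $H^*(X;\Q)$ is generated by one class $x$.}

Each $g\in\Gamma$ sends $x$ to $\pm x$. If $\deg x$ is even, an element fixing $x$ has positive Lefschetz number, so it is the identity. Then $|\Gamma|\le2$, which is excluded. Hence $X$ is a rational homology sphere of odd dimension $n\ge3$.

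Take $p$ and $L$ from Theorem~\ref{th:unb}. By Theorem~\ref{th:fill}(i) and Proposition~\ref{prop:morse},
$$
f(s)\le\dim H_*(\Lambda^{s+C},\Lambda^s)\le\sum_{s\le\ell(O)<s+C}\dim C_*(O).
$$
Fix $A>0$. By Proposition~\ref{prop:morse}(iii), the iterates of the prime closed geodesics of length at most $A$ contribute at most a constant $K_A$ to this sum. Apply Theorem~\ref{th:unb} with $K>K_A$. For every $s\in\bigcup_kp^kJ$, some prime closed geodesic longer than $A$ then has an iterate with length in $[s,s+C)$. Lemma~\ref{lem:count}, applied to the lengths of the prime closed geodesics of $L$, gives (\ref{e:growth}).

\vspace{2mm}
\noindent{\bf Case 2}. {\it The algebra $H^*(X;\Q)$ needs at least two generators.}

Here the existence of infinitely many closed geodesics is classical, and only (\ref{e:growth}) needs a proof. Let $\K=\Q$ and $\Lambda=\Lambda X$. We first extract from the argument of \cite{VS} that, for some $C$,
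\begin{equation}\label{e:betti}
\sum_{|i-s|\le C}\dim H_i(\Lambda)\longrightarrow\infty\qquad\hbox{as }s\to\infty .
\end{equation}

By \cite{VS}, the minimal model $(\wedge V,d)$ of $X$ has at least two odd generators. Moreover, ${\cal A}=\wedge(V\oplus\bar V)$ is a model of $\Lambda$, where $\deg\bar v=\deg v-1$ and $d\bar v=-\sigma(dv)$ for the derivation $\sigma:v\mapsto\bar v$. Order the generators by degree. Let $y_1,y_2$ be the first two odd ones, and let $x_1,\dots,x_l$ be the even ones before $y_2$. By minimality and parity, $dx_i$ lies in the ideal $(x_1,\dots,x_{i-1})$, and $dy_1,dy_2$ are decomposable polynomials in the $x_i$.

Put ${\cal A}_i={\cal A}/(x_1,\dots,x_i)$. In ${\cal A}_{i-1}$ the element $x_i$ is closed and is not a zero divisor. Hence
$$
\dim H^j({\cal A}_i)\le\dim H^j({\cal A}_{i-1})+\dim H^{j+1-\deg x_i}({\cal A}_{i-1}).
$$
The monomials $\bar y_1^a\bar y_2^b$ are closed in ${\cal A}_l$. Their classes are independent, as one sees in the quotient ${\cal A}/(V)=(\wedge\bar V,0)$. So $\dim H^j({\cal A}_l)\to\infty$ along the multiples $j$ of $\deg\bar y_1\cdot\deg\bar y_2$. This proves (\ref{e:betti}).

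By Gromov's theorem \cite{Gr} there is $C_1$ such that, for large $s$, all classes counted in (\ref{e:betti}) come from $\Lambda^{C_1s}$. The sum in (\ref{e:betti}) is then at most the total dimension, in the same degrees, of the critical groups of the orbits of length less than $C_1s$. An orbit $S^1\cdot c^m$ which contributes satisfies $|m\hat\mu(c)-s|\le C+3n$. For large $s$ it follows that
$$
\hat\mu(c)\ge\ell(c)/(2C_1).
$$

Let $(a_i)$ be the mean indices of all prime closed geodesics which satisfy this inequality. The finitely many with $a_i\le A$ make a bounded contribution, by Proposition~\ref{prop:morse}(iii). So every large $s$ lies within $C+3n$ of a positive multiple of some $a_i>A$, and Lemma~\ref{lem:count} applies. On $X$ we have $N_0(t)\le N(2C_1t)$ and $\sum1/a_i\le2C_1\sum1/\ell(c)$. This gives (\ref{e:growth}). \eop

\appendix
\section{Appendix:\quad Facts from Smith theory}\label{app}

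Let $\K=\F_p$. For odd $p$, the algebra $H^*(B\Z_p)$ is freely generated by an exterior class $\varepsilon$ of degree one and its Bockstein $u$. For $p=2$ it is $\K[u]$ with $\deg u=1$. Let $E$ be a complex of $\K[\Z_p]$-modules with cohomology bounded below. We write $H^*_{\Z_p}(E)$ for its hypercohomology, and put
$$
\hat H(E)=H^*_{\Z_p}(E)[u^{-1}],\qquad R=\hat H(\K).
$$
The ring $R$ has dimension one in every degree. For a $\Z_p$-space we apply these functors to its singular cochains.

\begin{description}
\item[(S1)] If $\dim H^*(E)<\infty$, then $\dim\hat H^0(E)\le\dim H^*(E)$. We call $E$ {\bf maximal} if equality holds. In that case $H^*_{\Z_p}(E)\to\hat H(E)$ is injective and $H^*_{\Z_p}(E)\to H^*(E)$ is onto.
\end{description}

To see this, compute $\hat H^0(E)$ as $H^m_{\Z_p}(E)$ for large even $m$, using the spectral sequence with second page $H^a(\Z_p;H^b(E))$. For $a>0$ we have $\dim H^a(\Z_p;V)\le\dim V$, with equality only for the trivial action. This gives the inequality. If $E$ is maximal, the action on $H^*(E)$ is trivial, and no differential enters or leaves a large even total degree. The second page has no $u$-torsion, so all differentials vanish. The last two assertions follow.

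\begin{description}
\item[(S2)] (Localization theorem, \cite{AP}.) Let $Z$ be equivariantly homotopy equivalent to a finite-dimensional $\Z_p$-CW complex, with $\dim H^*(Z)<\infty$. Then restriction gives an isomorphism $\hat H(Z)\cong H^*(Z^{\Z_p})\otimes R$.

\item[(S3)] (Steenrod, \cite[Chapters VII, VIII]{SE}.) Let $p$ be odd, let $Z$ be a finite complex, and let $\Z_p$ permute the factors of $Z^p$ cyclically. Then $C^*(Z^p)$ is equivariantly quasi-isomorphic to $H^*(Z)^{\otimes p}$. The $R$-module $\hat H(Z^p)$ is free on the classes $z^{\otimes p}$, where $z$ runs over a homogeneous basis of $H^*(Z)$. If all Steenrod operations of positive degree vanish on $z$, then $z^{\otimes p}$ restricts on the diagonal to a nonzero multiple of $z\,u^{(p-1)\deg z/2}$.
\end{description}

\end{document}
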